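\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}

\begin{document}
\title{Convex bodies with a sublinear number of concurrent normals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The concurrent normals conjecture asserts that every convex body in $\RR^n$ has an interior point lying on $2n$ normals to its boundary. We show that no lower bound proportional to $n$ is true. In every dimension there is a real analytic convex body of positive curvature with at most $22\,n^{19/20}$ normals through any point of the space. The body is obtained from the ball by a finite cascade of perturbations, which we control by reduction to the variable that runs along the normals.
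\end{abstract}

\section{Introduction}

Let $K\subset\RR^n$ be a convex body whose boundary is smooth and has positive curvature. The normal lines of $\partial K$ are the characteristics of the problem
\begin{equation}
|dv|=1\ \text{ in }K,\qquad v=0\ \text{ on }\partial K,
\end{equation}
and we ask how many of them are forced to meet. Define
\begin{equation}
N(K)=\sup_{x\in\RR^n}\ \sharp\{p\in\partial K:\ x\text{ lies on the normal line at }p\},
\qquad N(n)=\min_K N(K).
\end{equation}
An ellipsoid with different axes has $N(K)=2n$. The \emph{concurrent normals conjecture} (\cite[Problem A3]{CFG}, see also \cite[Conjecture 4.1]{DE}) states that any convex body has an interior point on the normals of $2n$ boundary points. It would imply $N(n)=2n$.

The conjecture is classical for $n=2$. It was proved by Heil for $n=3$ (\cite{Heil}), and by Pardon for $n=4$ and $C^{1,1}$ boundary (\cite{Pardon}). In every dimension it holds for centrally symmetric bodies, by the Lusternik--Schnirelmann theorem. Polytopes even have a point on $2n+2$ normals (\cite{NPS}). For general smooth bodies with $n\geq5$, the lower bounds in the literature are constants: six normals are found in \cite{GP} under mild conditions, following \cite{MM}. We know of no published upper bound below $2n$.

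Our goal is to show that $N(n)$ does not even grow linearly: it is $O(n^{19/20})$.

The method has a parallel in the study of characteristics by Angulo Ardoy and Guijarro (\cite{AG}). Near a conjugate point of high order, they reduce the equation of the conjugate locus to one equation of known degree in the radial variable, and so prove that conjugate times are Lipschitz (\cite[section 4]{AG}). We make the same kind of reduction in order to count characteristics near a whole sphere of them that meet at one point. Their distinction between cleave points, where different characteristics meet, and edge points, where they merge, also has a counterpart here: the sphere may have positive radius or radius zero.

Two further ingredients are needed. The first is an explicit perturbation that breaks a sphere of concurrent normals into three smaller ones, of which at most two focus at the same point. One would like to iterate it, gaining a factor $2/3$ each time. However, a smooth perturbation is almost quadratic on a sphere of very small radius, and there the gain is lost. The second ingredient bounds this loss. The small spheres are roots of the radial equation, so its degree limits how many of them occur together.

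\subsection{Outline}

Section 2 contains the definitions, the statements and some examples. Section 3 collects facts about multiplicities, and section 4 carries out the reduction to the radial variable. In section 5 we prove the main theorem, assuming the properties of one explicit function. They are checked in section 6.

\section{Statement of results.}

\subsection{Setting}

Let $h$ be a smooth function near the sphere of radius $\rho$ in a euclidean space $E$. The radius is $1$ unless we say otherwise. For $x\in E$, consider the following system in the unknowns $(u,t)\in E\times\RR$:
\begin{equation}\label{system}
\nabla h(u)-tu=x,\qquad |u|^2=\rho^2 .
\end{equation}
If $\rho=1$ and $\varepsilon>0$ is small, $1+\varepsilon h$ is the support function of a smooth convex body of positive curvature. Its normal line with outer direction $u$ is $\{\varepsilon(\nabla h(u)-tu):t\in\RR\}$. Thus the solutions of (\ref{system}) correspond to the normals through $\varepsilon x$.

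The \emph{multiplicity} of a zero of a smooth map $f:\RR^p\to\RR^p$ is the dimension of its local algebra. This is the quotient of the formal power series at that point by the Taylor series of the components of $f$.

The intermediate steps of the construction have symmetries, of the following kind.

\begin{dfn}\label{model}
A \emph{model} consists of an orthogonal decomposition $E=E_0\oplus E_1\oplus\dots\oplus E_l$, with $l\geq0$, and a function
$$h(u)=H(u^0,|u^1|^2,\dots,|u^l|^2).$$
We require that $H(u^0,s_1,\dots,s_l)$ is smooth near the set $\{|u^0|^2+\sum s_j=\rho^2,\ s_j\geq0\}$, and that the numbers $q_j=2\,\partial H/\partial s_j$ are pairwise different at each point of that set. The nonzero spaces $E_1,\dots,E_l$ are the \emph{blocks}.
\end{dfn}

The component of (\ref{system}) in a block is $(q_j-t)u^j=x^j$. We call a solution \emph{ordinary} if $t\neq q_j$ for all $j$. Otherwise $t=q_j$ for exactly one $j$, we have $x^j=0$, and rotating $u^j$ gives a sphere of solutions. To describe it, write $u=(u',u^j)$, $x=(x',x^j)$ and $h=H_j(u',|u^j|^2)$, and consider
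\begin{equation}\label{blocksystem}
\partial_{u'}H_j(u',s)-tu'=x',\qquad |u'|^2+s=\rho^2,\qquad t-2\,\partial_sH_j(u',s)=\tau .
\end{equation}

\begin{dfn}\label{resonance}
If $x^j=0$, a \emph{resonance} of the block $E_j$ at $x$ is a solution $(u',s,t)$ of (\ref{blocksystem}) with $\tau=0$ and $s\geq0$. If $x^j\neq0$, the block has no resonances at $x$.

A resonance is \emph{regular} if the Jacobian of (\ref{blocksystem}) with respect to $(u',s,t)$ is invertible there. Then (\ref{blocksystem}) determines a smooth function $s=S(\tau)$ for small $\tau$, which may take negative values. The \emph{order} of the resonance is the order of vanishing of $S$ at $0$.

A model is \emph{regular} if all its resonances, for all $x$, are regular.
\end{dfn}

The solutions of (\ref{system}) are therefore the ordinary ones, together with a sphere of radius $\sqrt s$ for each resonance. The order is positive exactly when this sphere is a point.

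\begin{dfn}\label{weight}
For a regular model, let $r(x)$ be the number of resonances at $x$. Let $\nu(x)$ be the sum of their orders plus the sum of the multiplicities of the ordinary solutions. Given $\alpha\geq2\beta>0$, the \emph{weight} at $x$ is $\alpha r(x)+\beta\nu(x)$, and
$$W_{\alpha,\beta}(h)=\sup_{x\in E}\big(\alpha r(x)+\beta\nu(x)\big).$$
A model is \emph{finite} if it is regular and this supremum is finite.
\end{dfn}

The inequality $\alpha\geq2\beta>0$ is assumed whenever a weight is mentioned. If there are no blocks, $\nu(x)$ is the number of solutions of (\ref{system}), counted with multiplicity.

\subsection{Results}

\begin{theorem}\label{main}
For every $n\geq2$ there is a convex body $K\subset\RR^n$, with real analytic boundary of positive curvature, such that
$$N(K)\leq 22\,n^{19/20}.$$
Indeed, this bound holds on a $C^\infty$-open set of bodies whose closure contains the unit ball.
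\end{theorem}

\begin{cor}
There is no $c>0$ such that, in all dimensions $n$, every smooth convex body has a point lying on $cn$ normals, even if the point is allowed to be outside the body.
\end{cor}

The theorem is proved by alternating two operations. The first one divides the blocks and gains nothing by itself. Its merit is that it leaves the coefficient $\beta$ unchanged.

\begin{prop}\label{split}
Let $h$ be a finite model.
\begin{enumerate}
\item Decompose each block orthogonally into $M$ nonzero subspaces. Given $\alpha,\beta$, there is a finite model $h'$ with these subspaces as blocks such that
$W_{\alpha,\beta}(h')\leq W_{M\alpha,\beta}(h)$.
\item There is a finite model without blocks for which (\ref{system}) never has more than
$$\sup_x\Big(\nu(x)+\sum 2\dim E_j\Big)$$
solutions, counted with multiplicity. Here $\nu$ refers to $h$, the sum runs over the resonances of $h$ at $x$, and $E_j$ is the block of the resonance.
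\end{enumerate}
\end{prop}

The second operation triples the number of blocks, but only doubles $\alpha$ when $\beta/\alpha$ is negligible.

\begin{prop}\label{gain}
Let $h$ be a finite model. Decompose each block orthogonally into a plane and three nonzero subspaces. Given $\alpha,\beta$, there is a finite model $h'$, in which the planes are added to $E_0$ and the other subspaces are the blocks, such that
$$W_{\alpha,\beta}(h')\leq W_{2\alpha+50\beta,\ \alpha+\beta}(h).$$
\end{prop}

It depends on the following function. Write the points of $\RR^2\oplus E_1\oplus E_2\oplus E_3$ as $(z_1,z_2,y^1,y^2,y^3)$, and set
\begin{equation}\label{g}
g=\frac{|y^1|^2+\kappa}{2(b-z_1)}-\frac{|y^2|^2+\kappa}{2(b-z_2)},
\qquad b=1.01,\quad \kappa=b^2-1-10^{-5}.
\end{equation}

\begin{prop}\label{three}
For any dimensions of $E_1,E_2,E_3$ and any $0<\rho\leq1$, the function $g$ is a regular model on the sphere of radius $\rho$, with $r(x)\leq3$ and $\nu(x)\leq50$ for all $x$. If $\rho=1$, then $r(x)\leq2$ for all $x$.
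\end{prop}

\subsection{Examples}\label{examples}

The ball is the model $h=0$ with the whole space as its only block. At $x=0$ there is one resonance, with $S\equiv1$. At any other point there are two simple solutions. Thus $W_{\alpha,\beta}=\alpha$.

Next take $h=\frac12(|y^1|^2-|y^2|^2)$ on $E_1\oplus E_2\oplus E_3$, which behaves like an ellipsoid with three groups of equal axes. All three blocks resonate at the origin. A generic quadratic perturbation breaks each sphere into $2\dim E_j$ points, and we find the usual $2n$ normals.

For the function $g$, the three sets where the blocks resonate have no common point. If the blocks have equal dimensions, propositions \ref{split} and \ref{three} give a body with at most $\frac43n+50$ normals through any point. This is the factor $2/3$ that we iterate.

\subsection{Extensions}

The exponent $19/20$ has not been optimized, and we do not determine the true order of $N(n)$. In particular, we do not know whether $N(n)$ tends to infinity. The bound in theorem \ref{main} is below $2n$ only for very large $n$. The remark at the end of the paper gives $N(n)<2n$ for $n\geq30$, and our estimates do not decide the dimensions from $5$ to $29$.

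\section{Preliminaries}

\subsection{Multiplicity}

The multiplicity of a zero is unchanged by a change of coordinates, by an invertible recombination of the equations, and by the elimination of unknowns with the implicit function theorem. In one variable it is the order of vanishing. Its semicontinuity is a standard companion of the preparation theorem (compare \cite{GG}). We include a proof of the version that we need.

\begin{lem}\label{mult}
Let $f_k\to f$ in $C^\infty$ be maps from a cube around $0\in\RR^p$ to $\RR^p$. Let $Z_k$ be finite sets of zeros of $f_k$ that shrink to $0$, each with total multiplicity at least $\mu$, for a positive integer $\mu$. Then $0$ is a zero of $f$ of multiplicity at least $\mu$.
\end{lem}
\begin{proof}
The product of the local algebras of $f_k$ at the points of $Z_k$ has a quotient algebra $A_k$ of dimension exactly $\mu$. Taylor expansion maps the smooth functions onto $A_k$ and kills the components of $f_k$. Multiplication by a coordinate on $A_k$ has a characteristic polynomial of degree $\mu$, whose roots are real and tend to $0$.

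Let $\mathcal P$ be the space of polynomials of degree less than $\mu$ in each variable. Newton interpolation at those roots, one variable at a time, assigns to a smooth $\varphi$ a polynomial $I_k\varphi\in\mathcal P$ with the same image in $A_k$. If $\varphi_k\to\varphi$ in $C^\infty$, then $I_k\varphi_k$ tends to the truncation $I\varphi\in\mathcal P$ of the Taylor series of $\varphi$ at $0$.

The kernel of $\mathcal P\to A_k$ has codimension $\mu$. Along a subsequence it converges to a subspace $\mathcal N$ of codimension $\mu$. This subspace contains $I(\varphi f^i)$ for every polynomial $\varphi$ and every component $f^i$ of $f$. So the local algebra of $f$ maps linearly onto $\mathcal P/\mathcal N$.
\end{proof}

\subsection{Some remarks on the definitions}\label{remarks}

\textbf{(a)} Adding $(|u^0|^2+\sum s_j-\rho^2)\varphi$ to $H$ shifts $t$ and all the $q_j$ by $2\varphi$, and preserves $\tau$. Hence regularity and $W_{\alpha,\beta}$ depend only on the restriction of $H$ to the hypersurface $|u^0|^2+\sum s_j=\rho^2$. They are also unchanged if we dilate the sphere, multiply $h$ by a positive constant, or add an affine function of $u^0$.

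\medskip\noindent\textbf{(b)} Definitions \ref{resonance} and \ref{weight} still make sense if we replace $\rho^2$ by a smooth function $R(t)$ in both (\ref{system}) and (\ref{blocksystem}), and restrict $t$ to an interval. We use them in this generality.

\medskip\noindent\textbf{(c)} Suppose that $|x_k|\to\infty$, and that $h_k$ are models with $H_k$ bounded in $C^\infty$. Divide the first equation in (\ref{system}) by $|x_k|$ and put $t=|x_k|t'$. A subsequence of these systems converges to $-t'u=e$, $|u|^2=\rho^2$, for a unit vector $e$. The limit has two simple solutions, both with $t'\neq0$. So for large $k$ there are no resonances, and the weight at $x_k$ is $2\beta$. In particular, $W_{\alpha,\beta}\geq2\beta$ for every regular model.

\subsection{The secular equation}

The next lemma is a version of the classical count of critical points of a quadratic polynomial on a sphere (see \cite{FG}), with a radius that depends on the multiplier.

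\begin{lem}\label{secular}
Let $y=(y^1,\dots,y^l)$ be the components of a vector in an orthogonal decomposition. Assume that $d$ of the summands are lines, which form $E_0$, and that the other $l-d$ are blocks.

Let $\lambda_1,\dots,\lambda_l$ be pairwise different numbers and $\xi$ a vector, all depending on $k$ and tending to $0$. Let $S_k\to S$ in $C^\infty([-\eta,\eta])$, where $S$ vanishes to finite order $m\geq0$ at $0$ and does not vanish elsewhere. Then, for large $k$, the system
$$(\lambda_i-\tau)y^i=\xi^i\quad(1\leq i\leq l),\qquad |y|^2=S_k(\tau),\qquad|\tau|\leq\eta$$
has only regular resonances, at most one for each block, and its weight is at most
$$(l-d)\alpha+(m+2d)\beta .$$
\end{lem}
\begin{proof}
We may assume that the set of blocks with $\xi^i\neq0$ does not depend on $k$. Say there are $p$ of them, and let $P$ consist of their indices and those of the $d$ lines. Define
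$$f(\tau)=S_k(\tau)-\sum_{\xi^i\neq0}\frac{|\xi^i|^2}{(\lambda_i-\tau)^2},
\qquad \tilde f(\tau)=f(\tau)\prod_{i\in P}(\lambda_i-\tau)^2 .$$
The function $\tilde f$ is smooth and tends to $S(\tau)\tau^{2p+2d}$. For large $k$ it has at most $m+2p+2d$ zeros, counted with multiplicity. We check that the contribution of each value of $\tau$ to $\nu$ is at most the order of $\tilde f$ there.

\begin{itemize}
\item If $\tau$ is none of the $\lambda_i$, we eliminate $y$, and the system becomes $f=0$.
\item If $\tau=\lambda_i$ for a block, a solution requires $\xi^i=0$. The system (\ref{blocksystem}), whose parameter is now $\tau-\lambda_i$, is triangular and gives $s=f(\tau)$. So there is at most one resonance, it is regular, and its order is that of $\tilde f$.
\item If $\tau=\lambda_i$ for a line, again $\xi^i=0$, and the system reduces to $(\lambda_i-\tau)y^i=0$, $(y^i)^2=f(\tau)$. If $f(\lambda_i)\neq0$, this has at most two solutions with $\tau=\lambda_i$, and they are simple. If $f$ has order $m'\geq1$ at $\lambda_i$, it has one, of multiplicity $m'+2$. Both cases are covered by the factor $(\lambda_i-\tau)^2$ in $\tilde f$.
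\end{itemize}
Thus $r\leq l-d-p$ and $\nu\leq m+2p+2d$, and the bound follows from $\alpha\geq2\beta$.
\end{proof}

\section{The weight is upper semicontinuous}

Let $h$ be a finite model. Let $x_k\to x$ and $\delta_k\to0$, and let $R_k\to\rho^2$ in $C^\infty$ on bounded intervals. Fix a smooth function $G_j$ on each block. We assume that
\begin{equation}\label{perturbed}
h_k(u)=h(u)+\delta_k\sum_jG_j(u^j)
\end{equation}
is a model for a decomposition that refines that of $h$, and we consider the system
\begin{equation}\label{systemk}
\nabla h_k(u)-tu=x_k,\qquad |u|^2=R_k(t)
\end{equation}
for $t$ in a fixed bounded interval. If $R_k\equiv\rho^2$, all solutions have bounded $t$.

\begin{lem}\label{reduction}
For large $k$, the solutions of (\ref{systemk}) fall into the following groups.
\begin{enumerate}
\item For each ordinary solution of $h$ at $x$, of multiplicity $\mu$, a set of ordinary solutions of total multiplicity at most $\mu$.
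\item For each resonance of a block $E_j$ of $h$ at $x$, a set that corresponds to solutions of
\begin{equation}\label{local}
\delta_k\nabla G_j(y)-\tau y=x^j_k,\qquad |y|^2=S_k(\tau),\qquad y\in E_j,
\end{equation}
with $\tau$ tending to $0$ uniformly. Here $x_k^j\to0$, and $S_k$ tends in $C^\infty$ near $0$ to the function $S$ of the resonance. The correspondence preserves ordinary solutions and their multiplicities, and resonances together with their regularity and order.
\end{enumerate}
\end{lem}
\begin{proof}
By compactness, the solutions of (\ref{systemk}) approach the set of solutions of (\ref{system}). This set is a finite disjoint union of ordinary solutions and spheres. Being ordinary is an open condition, so the first item follows from lemma \ref{mult}.

Near the sphere of a resonance, put $y=u^j$. Introduce two more unknowns by the equations $s=|y|^2$ and $\tau=t-2\,\partial_sH_j(u',s)$. Consider the following part of the enlarged system:
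$$\partial_{u'}\Big(H_j(u',s)+\delta_k\sum_{i\neq j}G_i(u^i)\Big)-tu'=x_k',\qquad
|u'|^2+s=R_k(t),\qquad t-2\,\partial_sH_j(u',s)=\tau .$$
It does not involve $y$, and it converges to (\ref{blocksystem}). The resonance is regular, so near it we can solve uniquely for $(u',s,t)$ as functions of $\tau$. They are defined on an interval independent of $k$ and converge in $C^\infty$. Let $S_k$ be the component $s$. The remaining equations are exactly (\ref{local}).

Now take a block of $h_k$ inside $E_j$. Its function $q$ is $q_j+\delta_kq^G$, where $q^G$ is the corresponding function for $G_j$. Hence $t-q=\tau-\delta_kq^G$. The same elimination therefore turns the system (\ref{blocksystem}) of this block for (\ref{systemk}) into its system (\ref{blocksystem}) for (\ref{local}), with the same parameter. Blocks outside $E_j$ cannot resonate in this group, because $t$ is close to $q_j$.
\end{proof}

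\begin{cor}\label{usc}
Suppose that $h_k=h$, with the same blocks. For large $k$, the resonances of (\ref{systemk}) are regular, and its weight is at most the weight of $h$ at $x$. Its resonances approach resonances of $h$ at $x$, and different ones approach different ones.
\end{cor}
\begin{proof}
For a resonance of order $m$, apply lemma \ref{secular} to (\ref{local}) with $l=1$, $d=0$ and $\lambda_1=0$. The group contains at most one resonance, and its weight is at most $\alpha+m\beta$.
\end{proof}

\section{Proof of the main theorem.}

In both propositions we take $h'=h+\delta\sum G_j(u^j)$ with $\delta>0$ small. Each $G_j$ will have the form in definition \ref{model} on the whole unit ball of $E_j$, with pairwise different functions $q^G$. Then $h'$ is a model for small $\delta$.

To show that $h'$ is regular and has weight at most $w$ for all small $\delta$, we argue by contradiction. It is enough to prove both things at $x_k$ along a subsequence, for any sequences $\delta_k\to0^+$ and $x_k\in E$. If $x_k$ is unbounded, this follows from \ref{remarks}(c). We may therefore assume $x_k\to x$ and use lemma \ref{reduction} with $R_k\equiv1$. The groups of the first kind do not increase the weight, so only (\ref{local}) has to be examined.

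\subsection{Proof of Proposition \ref{split}.}

Let $y^1,\dots,y^M$ be the components of $y\in E_j$, and take $G_j(y)=\frac12\sum i\,|y^i|^2$. Then (\ref{local}) is the system of lemma \ref{secular}, with $\lambda_i=i\delta_k$ and $d=0$. A resonance of order $m$ gives a group of weight at most $M\alpha+m\beta$, whose resonances are regular. This proves the first part.

For the second, use the same formula with a decomposition of $E_j$ into lines, and add all the lines to $E_0$. Now $l=d=\dim E_j$, and the group has total multiplicity at most $m+2\dim E_j$.\qed

\subsection{Proof of Proposition \ref{gain}.}

Put $\alpha'=2\alpha+50\beta$ and $w=W_{\alpha',\alpha+\beta}(h)$. Let $r_\varepsilon(x)$ be the number of resonances of $h$ at $x$ with $s\leq\varepsilon^2$.

\medskip\noindent\textbf{Claim}: there is $\varepsilon>0$ such that
\begin{equation}\label{claim}
\alpha'r(x)+\beta\nu(x)+\alpha r_\varepsilon(x)\leq w\qquad\text{for all }x.
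\end{equation}

\noindent\textbf{Proof of the claim}: Otherwise (\ref{claim}) fails for some $\varepsilon_k\to0$ and $x_k$. By \ref{remarks}(c), we may assume $x_k\to x$. Corollary \ref{usc} gives
$$\alpha'r(x_k)+\beta\nu(x_k)\leq\alpha'r(x)+\beta\nu(x)$$
for large $k$. It also shows that $r_{\varepsilon_k}(x_k)$ is at most the number of resonances at $x$ with $s=0$. Each of these has positive order, so $r_{\varepsilon_k}(x_k)\leq\nu(x)$. The left side of (\ref{claim}) is then at most $\alpha'r(x)+(\alpha+\beta)\nu(x)\leq w$, a contradiction.

\medskip
Fix this $\varepsilon$. We join $g$ to its quadratic part by the path
$$g^\theta(y)=\theta^{-2}\big(g(\theta y)-g(0)-\theta\langle\nabla g(0),y\rangle\big),\qquad 0<\theta\leq1,$$
$$g^0(y)=\frac{|y^1|^2-|y^2|^2}{2b}+\frac{\kappa\,(z_1^2-z_2^2)}{2b^3}.$$
By Taylor's formula, this is a smooth function of $\theta\in[0,1]$, $z$ and the $|y^i|^2$.

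For $\theta>0$, remark \ref{remarks}(a) identifies $g^\theta$ on the unit sphere with $g$ on the sphere of radius $\theta$, so proposition \ref{three} applies. The Hessian of $g^0$ has the five different eigenvalues $0$, $\pm1/b$, $\pm\kappa/b^3$. Dividing $g^0$ and $x$ by $k$, we can apply lemma \ref{secular} with $S_k\equiv1$, $l=5$ and $d=2$. We conclude that every $g^\theta$ is a regular model on the unit sphere, and
\begin{equation}\label{path}
W_{\alpha,\beta}(g^\theta)\leq\alpha'+\alpha\quad(0\leq\theta\leq1),\qquad W_{\alpha,\beta}(g^1)\leq\alpha'.
\end{equation}

Take a smooth $\chi:[0,\infty)\to[0,1]$ that equals $0$ on $[0,\frac12]$ and $1$ on $[1,\infty)$. On each block $E_j$, decomposed as in the statement, define
$$G_j(y)=|y|^2\,g^{\chi(|y|/\varepsilon)}(y/|y|).$$
It agrees with $g^0$ for $|y|\leq\varepsilon/2$, so it is smooth. The differences between its functions $q^G$ at $y$ are those of $g^{\chi(|y|/\varepsilon)}$ at $y/|y|$, so they do not vanish.

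Consider the group of a resonance of $h$ at $x$, with $s=S(0)$ and order $m$.

\begin{itemize}
\item Suppose $s=0$. Then $y\to0$ for the solutions in the group, so $G_j=g^0$ near them. By lemma \ref{secular}, the resonances are regular and the weight is at most
$$3\alpha+(m+4)\beta\leq\alpha'+\alpha+m\beta .$$

\item Suppose $s>0$ and $x_k^j/\delta_k$ is bounded. We may assume that it converges. With $\tau=\delta_kt'$, the system (\ref{local}) reads
$$\nabla G_j(y)-t'y=x_k^j/\delta_k,\qquad |y|^2=S_k(\delta_kt').$$
Since $|y|^2\to s$, the unknown $t'$ stays bounded. Also $S_k(\delta_kt')\to s$ in $C^\infty$ on bounded intervals. We apply corollary \ref{usc} to the model $G_j$ on the sphere of radius $\sqrt s$, which is equivalent to $g^{\chi(\sqrt s/\varepsilon)}$ by \ref{remarks}(a). The resonances are regular. By (\ref{path}), the weight is at most $\alpha'+\alpha$, and at most $\alpha'$ if $s>\varepsilon^2$.

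\item Suppose $s>0$ and $|x_k^j|/\delta_k\to\infty$ along a subsequence. Put $\tau=|x_k^j|t'$ and divide the first equation of (\ref{local}) by $|x_k^j|$. A subsequence of these systems converges to $-t'y=e$, $|y|^2=s$, with $|e|=1$. As in \ref{remarks}(c), there are no resonances, and the weight is at most $2\beta\leq\alpha'$.
\end{itemize}
Adding over all the groups, the weight at $x_k$ is at most the left side of (\ref{claim}).\qed

\subsection{Proof of Theorem \ref{main}.}

Choose the integer $L\geq0$ with $2\cdot600^L\leq n<2\cdot600^{L+1}$. We start with the ball and perform $L$ rounds. A round consists of the first part of proposition \ref{split} with $M=200$, followed by proposition \ref{gain}.

At the end there are $600^L$ blocks, and
$$\dim E_0=400\,(1+600+\dots+600^{L-1})<600^L .$$
So we can give the final blocks dimensions between $1$ and $a=\lceil n/600^L\rceil$ in such a way that the total dimension is $n$. This determines the dimensions at all the earlier stages.

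The coefficients are chosen backwards from the last round:
$$\alpha_0=2a,\quad\beta_0=1,\qquad
\alpha_{i+1}=200\,(2\alpha_i+50\beta_i),\quad\beta_{i+1}=\alpha_i+\beta_i .$$
All the pairs $(\alpha_i,\beta_i)$ and $(2\alpha_i+50\beta_i,\alpha_i+\beta_i)$ satisfy the inequality in definition \ref{weight}. By the two propositions, a round turns a finite model $h$ into a finite model $h'$ with
$$W_{\alpha_i,\beta_i}(h')\leq W_{\alpha_{i+1},\beta_{i+1}}(h).$$
The ball has $W_{\alpha_L,\beta_L}=\alpha_L$ by section \ref{examples}. After $L$ rounds we obtain a model with $W_{2a,1}\leq\alpha_L$. The second part of proposition \ref{split} now gives a smooth function $h$ for which (\ref{system}) has at most $\alpha_L$ solutions, with multiplicity, for every $x$.

To estimate $\alpha_L$, note that
$$\alpha_{i+1}+24\beta_{i+1}=424\,\alpha_i+10024\,\beta_i\leq424\,(\alpha_i+24\beta_i).$$
Moreover $2a+24\leq15\,n/600^L$ and $424<600^{19/20}$. Therefore
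$$\alpha_L\leq15\,n\Big(\frac{424}{600}\Big)^L\leq15\,n\,(600^L)^{-1/20}
\leq15\cdot1200^{1/20}\,n^{19/20}<22\,n^{19/20}.$$

Finally, the bound $\alpha_L$ holds for all functions in a $C^\infty$-neighborhood of $h$. Otherwise it would fail for some $h_k\to h$ and $x_k$. This contradicts \ref{remarks}(c) if $x_k$ is unbounded, and lemma \ref{mult} if it has a convergent subsequence. The bodies of positive curvature with support function $1+\varepsilon\tilde h$, for $\tilde h$ in this neighborhood and $\varepsilon>0$, form the required open set. Taking a polynomial $\tilde h$ gives a real analytic body.\qed

\section{Proof that at most two blocks resonate}

It remains to prove proposition \ref{three}. We write $\sigma_i=b-z_i$, so $\sigma_i\geq0.01$ on the unit ball. We also write $x=(\xi_1,-\xi_2,x^1,x^2,x^3)$. The functions
$$q_1=1/\sigma_1,\qquad q_2=-1/\sigma_2,\qquad q_3=0$$
are pairwise different, so $g$ is a model. The equations are symmetric under the exchange of the indices $1$ and $2$ together with $t\mapsto-t$.

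\subsection{The resonances are regular.}

Eliminating $s$ and $t$ from (\ref{blocksystem}) with $\tau=0$ gives
$$\nabla g_j(u')=x',\qquad\text{where}\quad g_j(u')=H_j(u',\rho^2-|u'|^2),\quad|u'|\leq\rho .$$
A resonance is regular when the Hessian of $g_j$ is invertible at $u'$.

For $c>0$, the function $(|y|^2+c)/\sigma$ has positive definite Hessian in $(\sigma,y)$ on $\{\sigma>0\}$. The function $g_3$ is given by (\ref{g}), so it is a difference of two such functions of separate variables. Hence $\nabla g_3$ is injective and has invertible differential.

Set $c=b^2-\kappa-\rho^2\geq10^{-5}$. Substituting the value of $|y^1|^2$, we find
\begin{equation}\label{g1}
g_1=b-\frac{\sigma_1}2-\frac{c+z_2^2+|y^2|^2+|y^3|^2}{2\sigma_1}-\frac{|y^2|^2+\kappa}{2\sigma_2},
\end{equation}
which has negative definite Hessian. By symmetry, $g_2$ has positive definite Hessian. Thus each block has at most one resonance at $x$, and it is regular.

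\subsection{The three blocks on the unit sphere.}

Let $\rho=1$, so $c=10^{-5}$, and suppose that the three blocks resonate at $x$. Then $x^1=x^2=x^3=0$. So at the resonance of each block, the components $y^i$ in the other two blocks vanish.

At the resonance of $E_3$ we have $2\xi_i=\kappa/\sigma_i^2>0$ for $i=1,2$. One of the $z_i$ is at most $1/\sqrt2$, and by symmetry we assume it is $z_1$. Then $\sigma_1>0.3$ and, as $\kappa<0.0201$,
$$0<2\xi_1<\tfrac14,\qquad \xi_2>0 .$$
At the resonance of $E_1$, which has its own values of $z_1$ and $z_2$, (\ref{g1}) gives
\begin{equation}\label{res1}
2\xi_1=1-\frac{c+z_2^2}{\sigma_1^2},\qquad \xi_2=\frac{z_2}{\sigma_1}+\frac\kappa{2\sigma_2^2}.
\end{equation}
The analogue of the first equation for $E_2$ shows that $\xi_2<\frac12$.

Since $c/\sigma_1^2\leq0.1$, the first equation in (\ref{res1}) implies $(z_2/\sigma_1)^2>0.65$. If $z_2>0$, the second equation gives $\xi_2>0.8$. If $z_2<0$, then $\sigma_2>1$ and it gives $\xi_2<-0.8+\kappa/2<0$. Both contradict $0<\xi_2<\frac12$, so $r(x)\leq2$.

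\subsection{Conclusion}

We finish with the bound for $\nu(x)$, for any $0<\rho\leq1$. The two components of (\ref{system}) in $\RR^2$ and the equation of the sphere are together equivalent to $|y^j|^2=P_j$ for $j=1,2,3$, where
\begin{align*}
P_1&=2\sigma_1^2\big(\xi_1+t(b-\sigma_1)\big)-\kappa,\qquad
P_2=2\sigma_2^2\big(\xi_2-t(b-\sigma_2)\big)-\kappa,\\
P_3&=\rho^2-\big((b-\sigma_1)^2+P_1\big)-\big((b-\sigma_2)^2+P_2\big).
\end{align*}
Let $J$ be the set of indices of the blocks that resonate at $x$. For $j\in J$ we have $x^j=0$, and we put $A_j=P_j$. For the other indices we put
$$A_1=P_1(1-t\sigma_1)^2-|x^1|^2\sigma_1^2,\qquad
A_2=P_2(1+t\sigma_2)^2-|x^2|^2\sigma_2^2,\qquad A_3=P_3t^2-|x^3|^2 .$$

At an ordinary solution we eliminate $y^j=x^j/(q_j-t)$. We obtain a zero $(\sigma_1,\sigma_2,t)$ of $A=(A_1,A_2,A_3)$ with the same multiplicity. Near a resonance of $E_j$, the first two equations of (\ref{blocksystem}) reduce in the same way to $s=P_j$ and $A_i=0$ for $i\neq j$. They define a smooth curve with coordinate $\tau$. So a resonance of positive order is a zero of $A$ whose multiplicity is that order. All these zeros are different, and only a resonance of $E_3$ can have $t=0$.

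We count the zeros over $\CC$. For $i=1,2$, the polynomial $A_i$ involves only $\sigma_i$ and $t$. Its degree in $\sigma_i$ is $d_i=3$ if $i\in J$, and $d_i=5$ otherwise. Its leading coefficient is $\pm2t$ or $\pm2t^3$, respectively. Hence
$$\CC[t,t^{-1}][\sigma_1,\sigma_2]/(A_1,A_2)$$
is a free module of rank $d_1d_2$ over $\CC[t,t^{-1}]$. The determinant $D(t)$ of multiplication by $A_3$ is a Laurent polynomial, equal to the product of the values of $A_3$ on the $d_1d_2$ pairs of roots. By the Smith normal form, its order at $t_0\neq0$ is the total multiplicity of the zeros of $A$ with $t=t_0$.

\medskip\noindent\emph{Behavior as $t\to\infty$.} After division by $t$ or $t^3$, the polynomial $A_1$ tends to $2\sigma_1^{d_1-1}(b-\sigma_1)$. So its roots tend to $0$ or $b$. If $1\in J$, then $P_1=0$ at the roots. If $1\notin J$, there are two possibilities along a subsequence:
\begin{itemize}
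\item $|t\sigma_1|\to\infty$, and then $P_1=|x^1|^2\sigma_1^2/(1-t\sigma_1)^2\to0$;
\item $t\sigma_1$ is bounded, and then $\sigma_1\to0$ and $P_1\to-\kappa$.
\end{itemize}
Thus all limit values of $(b-\sigma_1)^2+P_1$ lie in $\{0,b^2,b^2-\kappa\}$, and the same holds for the index $2$. As $0<\rho^2<b^2-\kappa$, the function $P_3$ stays away from $0$ and $\infty$ on all pairs of roots. So $D\neq0$. Its top degree is $2d_1d_2$ if $3\notin J$, and $0$ if $3\in J$.

\medskip\noindent\emph{Behavior as $t\to0$.} As a polynomial in $t\sigma_i$, the function $t^2A_i$ has leading coefficient $\pm2$ and bounded coefficients. Hence $t\sigma_1$, $t\sigma_2$ and $t^2P_3$ stay bounded on all pairs of roots.

\medskip
If $3\notin J$, it follows that $D$ is a polynomial, and
\begin{equation}\label{nu1}
\nu(x)\leq2d_1d_2 .
\end{equation}

Suppose $3\in J$, with a resonance of order $m$. At $t=0$ we have $A_i=c_i\sigma_i^2-\kappa$ for $i=1,2$, and $c_i\neq0$ because the resonance provides a root. So each $A_i$ has two roots that are holomorphic at $t=0$. Four of the factors of $D$ are then holomorphic at $0$, and one of them is the function $S$ of the resonance. The other factors are $O(|t|^{-2})$. The order of $D$ at $0$ is thus at least $m-2(d_1d_2-4)$, and $D$ has at most $2(d_1d_2-4)-m$ nonzero roots. Adding $m$, we get
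\begin{equation}\label{nu2}
\nu(x)\leq2d_1d_2-8 .
\end{equation}
In both cases $\nu(x)\leq50$, which completes the proof of proposition \ref{three}.\qed

\paragraph{Remark.} Let $\rho=1$, and let $a_j=\dim E_j$, so that $n=2+a_1+a_2+a_3$. The bounds (\ref{nu1}) and (\ref{nu2}) are:
$$\begin{array}{c|ccccc}
J&\emptyset&\{1\},\{2\}&\{3\}&\{1,2\}&\{1,3\},\{2,3\}\\\hline
\nu\leq&50&30&42&18&22
\end{array}$$
If $a_1,a_2\geq10$ and $a_3\geq8$, then $\nu+\sum_{j\in J}2a_j\leq2n-2$ in every case. So the second part of proposition \ref{split}, applied directly to $g$, gives $N(n)<2n$ for all $n\geq30$.

\end{document}
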